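# On Turán's Theorem and Sum-of-Squares in TFNP

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a natural TFNP characterization of the Sum-of-Squares proof system. A search problem has a low-degree, small-coefficient Sum-of-Squares proof of totality exactly when it black-box reduces to BAD COLORING. This is the problem behind Turán's bound for $k$-partite graphs, with $k$ allowed to be exponentially large. The resulting class is closed under Turing reductions. It contains the multi-collision class PAP, the iterated pigeonhole class PLC, and the search version of Turán's theorem. We also show that the two-color case, and hence Mantel's theorem, lies in neither PAP nor PLC, and in particular not in PPP. These separations use a collision-free pseudoexpectation describing a graph with $N+\mathrm i$ red and $N-\mathrm i$ blue vertices, where $\mathrm i^2=-1$.

## 1 Introduction

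In the black-box setting, many subclasses of TFNP correspond to proof systems. PLS corresponds to Resolution [BKT14] and PPA to Nullstellensatz over $\mathbb F_2$ [GKRS19]. PPAD and PPADS correspond to unary Nullstellensatz and unary Sherali–Adams [GHJ+22]. Polynomial Calculus has a class as well [BFI23]. Each correspondence names one combinatorial principle that accounts for everything the proof system can do, and turns proof lower bounds into oracle separations. See [dRGR22] for a survey.

Sum-of-Squares (SoS) is a conspicuous omission. A general construction [BFI23] attaches a search problem to any well-behaved proof system, but that problem just expresses the system's soundness.

**Question 1.** Is there a natural search problem that is complete for Sum-of-Squares?

A second question comes from extremal combinatorics. Pasarkar, Papadimitriou and Yannakakis [PPY23] defined the class PLC, which captures iterated pigeonhole arguments. They also defined a hierarchy of PPP-hard problems based on the theorems of Mantel and Turán. They remarked that these problems seem quite different from PLC, and left the relationship undetermined.

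**Question 2.** Do the Mantel and Turán problems belong to PPP, or to PLC?

We answer both questions in the black-box setting.

### 1.1 Our Results

The following problem is from [PPY23].

**Definition 1.1 ($k$-BAD COLORING).** Let $k\ge2$, $N\ge1$ and $L=\binom k2N^2+1$.

- **Input.** A coloring of $kN$ vertices with $k$ colors, and a list of $L$ edges. We call the indices of the list *names*.
- **Solutions.** A name whose edge has endpoints of the same color (this includes loops), or two names with the same edge.

If the color classes have sizes $n_1,\dots,n_k$, then

$$\#\{\text{bichromatic pairs}\}=\binom k2N^2-\frac12\sum_{\gamma}(n_\gamma-N)^2, \tag{1}$$

so a solution exists. A solution consists of at most two names however large $k$ is. We can therefore let both $k$ and $N$ be exponential. We call this unrestricted problem BAD COLORING, and the class it defines PCS, for *Polynomial Cauchy–Schwarz*.

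#### 1.1.1 A class for Sum-of-Squares

Let $\mathrm{SoS}(R)$ be the minimum of degree plus log-size over unary SoS proofs that $R$ is total (Section 2.2).

**Theorem 1.2.** Let $R$ be a total query search problem.

- (a) $R$ has a reduction to BAD COLORING of complexity $O(\mathrm{SoS}(R))$.
- (b) If $R$ has a Turing reduction to BAD COLORING with $c$ calls and complexity $\kappa$, then $\mathrm{SoS}(R)=O(c\kappa)$.

Thus $R\in\mathrm{PCS}^{dt}$ if and only if $\mathrm{SoS}(R)$ is polylogarithmic, and $\mathrm{PCS}^{dt}$ is closed under Turing reductions.

Allowing real coefficients of quasipolynomial magnitude gives the same class (Lemma 2.1). SoS lower bounds now yield separations. For example, the degree bound for Tseitin formulas [Gri01b] gives $\mathrm{PPA}^{dt}\not\subseteq\mathrm{PCS}^{dt}$.

#### 1.1.2 PC​S and the pigeonhole classes

Jain, Li, Robere and Xun [JLRX24] studied the problem of finding $t$ pigeons in one hole. Their hierarchy ends with the class PAP, where $t$ is polynomial, since larger collisions cannot be written down. Equation (1) counts colliding pairs instead, and this remains meaningful for exponentially crowded holes.

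**Theorem 1.3.** $\mathrm{PCS}^{dt}$ contains $\mathrm{PAP}^{dt}$, $\mathrm{PLC}^{dt}$, and $k$-TURÁN for every polylogarithmic $k$.

The first two inclusions are strict, and two colors suffice to show it.

**Theorem 1.4.** Every depth-$d$ Turing reduction with $c$ calls from 2-BAD COLORING to $t$-PIGEON satisfies $td(c+d)=\Omega(N)$. This holds whatever the sizes of the instances it calls.

**Theorem 1.5.** 2-BAD COLORING is not in $\mathrm{PLC}^{dt}$.

**Corollary 1.6.** For every constant $k\ge2$, neither $k$-BAD COLORING nor $k$-TURÁN is in $\mathrm{PAP}^{dt}$ or in $\mathrm{PLC}^{dt}$. In particular MANTEL, which is 2-TURÁN, is not in $\mathrm{PPP}^{dt}$.

### 1.2 Our Techniques

For Theorem 1.2 we turn each square $q^2$ into two color classes of sizes $N+q$ and $N-q$. By (1), the proof then says that there are too many bichromatic pairs. A routing lemma converts this identity into a locally computable edge list.

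The separations rest on the main idea of [JLRX24]. Suppose that harmless partial inputs stay harmless when glued together, and that a pseudoexpectation weights them. Then a family with no $t$ compatible members has weight at most $t-1$. A reduction to collision finding, on the other hand, must overload some hole.

To apply this idea we need a fictitious graph that beats Mantel's bound. We obtain one from

$$(N+\mathrm i)(N-\mathrm i)=N^2+1.$$

We evaluate the probabilities of a uniformly random coloring at these complex class sizes and take real parts. For small partial inputs the results are positive.

PLC needs more, because an iterated pigeonhole argument repeatedly picks an element of a large set, and a decision tree cannot do that. We apply two switching lemmas, one for the edge list and one for the colors. Afterwards shallow trees can pick canonical elements, except on a set of tiny pseudo-probability, and the collision argument applies again.

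### 1.3 Related Works

**Relationship with the work of Jain, Li, Robere and Xun.** Lemma 4.2 is their lemma on $t$-wise inconsistent families, reproved for our setting. Collision-free pseudoexpectations for $t=2$ are due to Fleming, Grosser, Pitassi and Robere [FGPR24]. Gluing appears in [GHJ+22] and implicitly in [BCE+98]. The Turing closure of $\mathrm{PCS}^{dt}$ contrasts with PPP [FGPR24] and PWPP [Hub26], which are not Turing-closed in the black-box setting.

**Relationship with earlier characterizations.** The closest results are the characterizations of Sherali–Adams in [GHJ+22] and [BB22]. Our routing lemma combines the monomial pairing of [GHJ+22] with the standard proof that PPADS is contained in PPP. The SoS proof of the ordinary pigeonhole principle is from [GHP02].

**Other ingredients.** Our weights use Grigoriev's knapsack functional [Gri01a], evaluated at a non-real point. Using a switching lemma to separate a counting principle from the pigeonhole principle goes back to [Ajt90, BP96]. Lemma 5.1 is a version of the matching switching lemma [PBI93, KPW95], with the encoding proof of [Bea94].

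### 1.4 Open problems

1. Is the hierarchy of $k$-BAD COLORING problems strict? We do not show that many colors are necessary in Theorem 1.2.
2. Does Theorem 1.5 extend to Turing reductions?
3. Can the inclusions of Theorem 1.3 be made uniform? We prove them only for decision trees.

**Paper Organization.** Section 2 gives definitions. Section 3 proves the characterization. Sections 4 and 5 prove the separations, and Section 6 proves the inclusions.

## 2 Preliminaries

### 2.1 Decision Tree TFNP

A total query search problem is a relation $R\subseteq\{0,1\}^n\times O$ in which every input has a valid output. "Polylogarithmic" refers to the input length $n$. We identify a conjunction of literals with its 0/1-valued polynomial. It is *witnessing* if some one output is valid on every input satisfying it. For the problem of finding a false clause of a CNF, this means that it falsifies a clause.

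In a *reduction of depth $d$*, each table entry of the target instance is computed by a depth-$d$ decision tree. Each target solution is translated back by another such tree. The *complexity* is $d$ plus the logarithm of the size of the target instance. Computing entries bit by bit changes this measure at most quadratically.

A *Turing reduction* makes $c\ge1$ adaptive calls to such instances. It may read $d$ input bits before each call and at the end. It must be correct for every sequence of valid replies.

For a class $\mathsf A$, the class $\mathsf A^{dt}$ consists of the problems with polylogarithmic-complexity reductions to its defining problem. We use the following problems.

- **$t$-PIGEON.** Given a map from $(t-1)N+1$ pigeons to $N$ holes, find $t$ pigeons in one hole. The case $t=2$ defines PPP, and polylogarithmic $t$ defines PAP.
- **LONG CHOICE**, which defines PLC. Let $|U|=2^r$. Given predicates $P_j:U^{j+2}\to\{0,1\}$ for $0\le j\le r-2$, find distinct $a_0,\dots,a_r$ such that, for each $j$, the value $P_j(a_0,\dots,a_j,a_l)$ is the same for all $l>j$.
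- **$k$-TURÁN.** Given $\binom k2N^2+1$ edges on $kN$ vertices, find a loop, a repeated edge, or names forming a $(k+1)$-clique.

For $0\le j\le r-1$, $\bar a\in U^j$ and $b\in\{0,1\}^j$, define

$$\mathrm{cell}(\bar a,b)=\{y\in U\setminus\bar a:\ P_l(a_0,\dots,a_l,y)=b_l\text{ for all }l<j\}.$$

Call $(\bar a,b)$ *valid* if each $a_l$ lies in the cell of the length-$l$ prefix. A valid pair with $j=r-1$, together with two elements of its cell, is a solution of LONG CHOICE.

### 2.2 Sum-of-Squares

All polynomials are multilinear functions on $\{0,1\}^n$, and $\|q\|$ is the $\ell_1$-norm of the coefficients. A *unary SoS proof* for $R$ is an identity

$$1+\sum_j q_j^2=\sum_s D_s, \tag{2}$$

where the $q_j$ have integer coefficients and the $D_s$ are witnessing conjunctions, possibly repeated. Its degree is the maximum of all $2\deg q_j$ and $\deg D_s$. Its size is $\sum_j(1+\|q_j\|)$ plus the number of $D_s$.

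The usual definition also allows terms $-D$ on the right. Since $D=D^2$, these can be moved to the left, which changes $\mathrm{SoS}(R)$ by at most a constant factor.

We write $\vdash f\ge0$ if $f=\sum_jq_j^2-\sum_s\lambda_sD_s$ with real coefficients and witnessing $D_s$. The *weight* of this derivation is $\sum_s|\lambda_s|$.

**Lemma 2.1.** If $\vdash-1\ge0$ with degree $d$ and weight $W$, then $\mathrm{SoS}(R)=O(d\log n+\log W)$.

*Proof.* Let $B=(2n+1)^d$. There are at most $B$ distinct $D_s$. By diagonalizing the Gram matrix, we may assume there are at most $B$ squares. Since $q_j^2\le W$ on the cube, each coefficient of $q_j$ has magnitude at most $2^d\sqrt W$. Hence $\|q_j\|\le B^2\sqrt W$.

Let $T$ be the least integer above $4B^4\sqrt W$. Round $Tq_j$ and $T^2\lambda_s$ to integers, obtaining $q_j'$ and $\lambda_s'$. Then

$$\sum_s\lambda'_sD_s-\sum_j q_j'^2=T^2+e,\qquad \|e\|\le4TB^4\sqrt W<T^2 .$$

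So $T^2-1+e$ is a nonnegative integer combination of $1$, monomials $M$, and polynomials $1-M$. Each of these is its own square. ∎

## 3 Bad Coloring and Sum-of-Squares

### 3.1 From proofs to reductions

**Lemma 3.1 (Routing).** Let $g_1,\dots,g_a$ be Boolean functions, each depending on at most $d$ variables, with $\sum_j g_j=L$ identically. Then there are a set $A$ with $|A|\le a3^d$ and injections

$$\Phi_x:[L]\sqcup A\longrightarrow\{j:g_j(x)=1\}\sqcup A$$

such that each value $\Phi_x(y)$ can be computed by reading at most $d$ bits of $x$.

*Proof.* Expand each $g_j$ as a sum of at most $3^d$ monomials with coefficients $\pm1$. Call these terms *tokens*, and let $A$ be the set of all positive tokens. Regard the elements of $[L]$ as copies of the monomial $1$. Since $\sum_jg_j=L$, there is a monomial-preserving bijection $\varphi$ from $A$ to the union of $[L]$ and the negative tokens.

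On input $x$, call a token *true* if its monomial equals 1. Within each $g_j$, match true positive tokens with true negative tokens by a fixed rule that depends only on the variables of $g_j$. If $g_j(x)=1$, this leaves exactly one positive token unmatched. Otherwise it leaves none.

Set $\Phi_x(y)=\varphi^{-1}(y)$ for $y\in[L]$. For a positive token $\tau$ of $g_j$, set

$$\Phi_x(\tau)=\begin{cases}\tau&\text{if $\tau$ is false,}\\ \varphi^{-1}(\tau')&\text{if $\tau$ is true and matched with $\tau'$,}\\ j&\text{if $\tau$ is true and unmatched.}\end{cases}$$

A false token is the image only of itself. A true token $\tau$ is the image only of $\varphi(\tau)$, if $\varphi(\tau)\in[L]$, and otherwise only of the token matched with $\varphi(\tau)$. An index $j$ is the image only of the unmatched token of $g_j$. So $\Phi_x$ is injective. ∎

*Proof of Theorem 1.2(a).* Take a proof (2) of degree $d$ and size $S$, with $m\ge1$ squares. Let $N=\max(1,\max_j\|q_j\|)$.

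*The coloring.* For each $j$ introduce two colors $j^+,j^-$ and $N$ couples of vertices. Write $q_j$ as a sum of signed monomials $\pm M$, and give each one a couple of its own. If $M(x)=1$, both vertices of the couple get the color $j^\pm$ matching the sign. If $M(x)=0$, they get one color each. Unused couples also get one color each.

The two classes then have sizes $N+q_j(x)$ and $N-q_j(x)$. Let $\beta_P$ indicate that the pair $P$ is bichromatic, and let $L=\binom{2m}2N^2+1$. By (1) and (2),

$$\sum_P\beta_P+\sum_sD_s=L .$$

Every summand depends on at most $d$ variables, so Lemma 3.1 gives $A$ and $\Phi_x$.

*The edge list.* Add $|A|$ new colors, each with $N$ new vertices permanently of that color. With $k=2m+|A|$, this creates $A'=\bigl(\binom k2-\binom{2m}2\bigr)N^2\ge|A|$ new pairs that are always bichromatic. The instance must have $L+A'$ names.

Identify $A$ with a subset of the new pairs. Give each of the other new pairs a name of its own. Identify the remaining names with $[L]\sqcup A$, and let the edge of such a name $y$ be:

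- the pair $\Phi_x(y)$, if $\Phi_x(y)\in A$;
- the pair $P$, if $\Phi_x(y)$ is the index of $\beta_P$;
- a loop, if $\Phi_x(y)$ is the index of some $D_s$.

Edges of the first two kinds are bichromatic and distinct. So every solution contains a name of the third kind. That name identifies a true witnessing conjunction, and hence a valid output for $R$. The depth is $O(d)$ and $\log(kN)=O(d+\log S)$. ∎

### 3.2 From reductions to proofs

*Proof of Theorem 1.2(b).* Consider one instance computed by depth-$d$ trees. Let $P$ range over pairs and loops, with $\beta_P=0$ for loops. Let $e_{j,P}$ indicate that name $j$ has edge $P$, and put $y_P=\sum_je_{j,P}$. Then

$$(\beta_P-y_P)^2=\beta_P-y_P+2(1-\beta_P)y_P+\sum_{j\ne j'}e_{j,P}e_{j',P}.$$

Sum over $P$, using $\sum_Py_P=L$ and (1). This gives

$$2+\sum_\gamma(n_\gamma-N)^2+2\sum_P(\beta_P-y_P)^2=4\sum_P(1-\beta_P)y_P+2\sum_P\sum_{j\ne j'}e_{j,P}e_{j',P}.$$

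Expand the right side over the leaves of the trees. We obtain an identity

$$1+\sum q^2=\sum_sE_s \tag{3}$$

of degree $O(\kappa)$ and size $2^{O(\kappa)}$. Each conjunction $E_s$ forces a particular reply to be valid.

Now unfold the Turing reduction into a tree. A read branches on its outcomes, and a call branches on the conjunctions $E_s$ of (3), continuing with the corresponding reply. At each node let $C$ be the product of the conjunctions along the path. Working up from the leaves, we write $-C$ as a sum of squares minus a sum of witnessing conjunctions.

- At a leaf, $C$ is zero or witnessing, because the reduction is correct.
- At a read, $-C$ is the sum of the corresponding expressions for the children.
- At a call, (3) gives $-C=\sum(Cq)^2+\sum_s(-CE_s)$.

At the root $C=1$, and we obtain a proof of degree $O(c\kappa)$ and size $2^{O(c\kappa)}$. ∎

## 4 Separation from the Pecking Order

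### 4.1 An imaginary coloring

Consider 2-BAD COLORING with $2N$ vertices and $L=N^2+1$ names.

A *position* consists of a partial red/blue coloring and a partial injection from names to pairs. Every pair in the image must have both endpoints colored, with different colors. The *items* of a position $\pi$ are its colored vertices, its used names and its used pairs, and $|\pi|$ is their number. Positions are *consistent* if their union is a position. If they are not, two of them disagree on a common item.

Every vertex, name and pair can be *queried*. The possible *answers* are the following positions.

- For a vertex: its two colorings.
- For a name $j$: all positions $\{j\mapsto uv,\ u\text{ red},\ v\text{ blue}\}$.
- For a pair $P$: its two monochromatic colorings, and all positions that color $P$ bichromatically and give it a name.

Answers have size at most 4. Distinct answers to one query are inconsistent.

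Write $(u)_a=u(u-1)\cdots(u-a+1)$. Suppose $\pi$ has a coloring $\chi$ with $a$ red and $b$ blue vertices, and has $m$ edges. Define

$$K(\chi)=\frac{(N+\mathrm i)_a\,(N-\mathrm i)_b}{(2N)_{a+b}},\qquad w(\pi)=\frac{\operatorname{Re}K(\chi)}{(L)_m}.$$

Both functions are zero on inconsistent unions.

**Lemma 4.1.** If $|\pi|\le N/2$, then $w(\pi)>0$. Moreover, for every query, $w(\pi)=\sum_\alpha w(\pi\cup\alpha)$, where $\alpha$ ranges over the answers.

*Proof.* Each factor of $(N+\mathrm i)_a$ has argument in $(0,2/N)$, and each factor of $(N-\mathrm i)_b$ has argument in $(-2/N,0)$. So $|\arg K(\chi)|\le1$, and $w(\pi)>0$.

Coloring a new vertex multiplies $K$ by $\frac{N+\mathrm i-a}{2N-a-b}$ or by $\frac{N-\mathrm i-b}{2N-a-b}$. These sum to 1, which handles vertex queries. They also give

$$\sum_uK(\chi\cup\{u\text{ red}\})=(N+\mathrm i)K(\chi),\qquad\sum_vK(\chi\cup\{v\text{ blue}\})=(N-\mathrm i)K(\chi).$$

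Applying one identity after the other,

$$\sum_{u,v}K(\chi\cup\{u\text{ red},v\text{ blue}\})=L\cdot K(\chi).$$

For an unused name we must omit the $m$ used pairs, each of which contributes $K(\chi)$. The remaining sum is $(L-m)K(\chi)$, and $(L-m)/(L)_{m+1}=1/(L)_m$.

For an unused pair, first sum over its colorings. In each bichromatic case there are $L-m$ available names, and the same calculation applies. For a used name or pair, exactly one answer is consistent with $\pi$, and it adds nothing. ∎

It follows that $w(\pi)$ equals the sum of $w$ over the leaves of any tree of queries started at $\pi$, provided all sizes stay at most $N/2$. We will also use the estimate

$$|K(\chi)|\le\Bigl(\frac{N+1}{2N-a-b}\Bigr)^{a+b}\le2\cdot2^{-(a+b)}\qquad\text{if }(a+b)^2\le N/4. \tag{4}$$

### 4.2 Collision-freedom

**Lemma 4.2 (after [JLRX24]).** Let $\rho$ be a position and $\mathcal F$ an indexed family of positions of size at most $d$, with $|\rho|+4td^2\le N/2$. Suppose no $t$ members are jointly consistent with $\rho$. Then

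$$\sum_{C\in\mathcal F}w(\rho\cup C)\le(t-1)\,w(\rho).$$

*Proof.* We build a tree of queries starting at $\rho$. At the current position $\pi$, call a member *live* if it is consistent with $\pi$ but not contained in it. In each round, take a maximal consistent subfamily of the live members and query all its items. This subfamily has at most $t-1$ members.

Any other live member disagrees with one of these on an item that is not in $\pi$. So in each round, every live member either becomes inconsistent with the position or has one more of its items in the position. After $d$ rounds no member is live. The tree makes at most $(t-1)d^2$ queries.

At each leaf $\pi$, at most $t-1$ members are contained in $\pi$, and the others are inconsistent with it. By Lemma 4.1,

$$\sum_Cw(\rho\cup C)=\sum_{\pi}\sum_Cw(\pi\cup C)\le(t-1)\sum_\pi w(\pi)=(t-1)w(\rho).\qquad∎$$

*Proof of Theorem 1.4.* Suppose $td(c+d)\le\varepsilon N$ for a small constant $\varepsilon$. We run the reduction while maintaining a position $\rho$. To answer a read, we query the table entry containing that bit and take any consistent answer. One exists by Lemma 4.1.

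Consider a call with $H$ holes and $(t-1)H+1$ pigeons. Each pigeon's decision tree becomes a tree of queries, whose leaves $C$ have size at most $4d$. For each pigeon, $\sum_Cw(\rho\cup C)=w(\rho)$. So the leaves leading to some one hole have total weight greater than $(t-1)w(\rho)$.

By Lemma 4.2, some $t$ of these leaves are jointly consistent with $\rho$. They belong to distinct pigeons, because distinct leaves of one tree are inconsistent. We add them to $\rho$ and reply with this collision.

Throughout, $|\rho|=O(ctd)$, so both lemmas apply. When the reduction gives its output, we query the names in it. The resulting position gives these names distinct bichromatic edges. On any input extending this position, all our replies are valid and the output is wrong. ∎

## 5 Separation from Long Choice

### 5.1 Padding and switching

We can enlarge an instance of 2-BAD COLORING from parameter $N$ to $N'$ as follows. Add $N'-N$ fixed couples, each consisting of a red and a blue vertex. For every old vertex $v$ and every couple, reserve a name. Its edge joins $v$ to the member of the couple whose color is opposite to that of $v$. There remain $N^2+1+H$ names, where $H=(N'-N)^2$ is the number of red–blue pairs of new vertices. We use this construction in two ways.

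**(P1)** Give each of the $H$ new pairs a name of its own. Then a position of the small instance determines a position of the large one. Every query to the large instance can be answered with $O(1)$ queries to the small one.

**(P2)** Treat the $H$ new pairs as *buffer slots*. Define BUFFERED$(N,H)$ to have $2N$ colored vertices and $N^2+1+H$ names, each pointing to a pair or to a buffer slot. A solution is a name pointing to a monochromatic pair, or two names with the same target. When $H$ is a square, this problem reduces to 2-BAD COLORING.

We need two switching lemmas. The first is Håstad's [Hås86]. Leave each variable of a width-$v$ DNF free with probability $p$, and otherwise set it uniformly at random. Then the restricted DNF requires decision trees of depth at least $s$ with probability at most $(C_0pv)^s$, for an absolute constant $C_0$.

For the second, fix an ordered list of *terms*, each a matching between names and slots with at most $\ell$ edges. Given a matching $\eta$, the *search* maintains a matching $\mu$, initially empty. In each round it finds the first term $T$ that is *compatible*, meaning that $\eta\cup\mu\cup T$ is a matching.

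- If there is no such term, the search fails.
- If $T\subseteq\eta\cup\mu$, the search returns $T$.
- Otherwise, an adversary takes each endpoint of an edge of $T\setminus(\eta\cup\mu)$ in turn. If that endpoint is still unmatched, the adversary gives it an unmatched partner. These edges are added to $\mu$, which completes the round.

**Lemma 5.1.** Suppose there are $h+a$ names and $h+b$ slots, with $a,b\le\Lambda$ and $h\ge8\ell\Lambda^4$. Let $\eta$ be a uniformly random matching of size $h$. The probability that the adversary can make the search complete $s\ge1$ rounds is at most $2^{-s}$.

*Proof.* Fix such a run. In round $j$, let $\sigma_j$ be the set of missing edges of the term, and let $\mu_j$ be the set of edges added. The edges of $\sigma_j$ avoid all earlier $\mu_l$, and $\mu_l$ covers the endpoints of $\sigma_l$. So $\eta'=\eta\cup\sigma_1\cup\dots\cup\sigma_s$ is a matching of size $h+m$, for some $m\ge s$.

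For each of the $m$ edges, record its index in its term, whether it is the last of its round, and the partners given to its two endpoints. A partner chosen in round $j$ is either unmatched in $\eta'$ or an endpoint of $\sigma_j$. So once $\sigma_j$ is known, each partner is one of at most $\Lambda$ known candidates. There are at most $(2\ell\Lambda^2)^m$ records.

The record and $\eta'$ determine $\eta$. Indeed, the term of round $j$ is the first one compatible with

$$\eta\cup\mu_1\cup\dots\cup\mu_{j-1}\cup\sigma_j\cup\dots\cup\sigma_s.$$

The record then identifies $\sigma_j$ and $\mu_j$, and we proceed to round $j+1$.

The number of matchings of size $h+m$ is at most $(\Lambda^2/h)^m$ times the number of size $h$. So the probability is at most $\sum_{m\ge s}(2\ell\Lambda^4/h)^m\le2^{-s}$. ∎

### 5.2 Proof of Theorem 1.5

Let $H=N^{10}$ and $L=N^2+1$. By (P2), it suffices to rule out a depth-$d$ reduction from BUFFERED$(N,H)$ to LONG CHOICE on $2^r$ elements, where $d$ and $r$ are polylogarithmic in $N$. Suppose there is one, and let $N$ be large.

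Call a partial input of BUFFERED *legal* if its names have distinct targets and every pair it uses is colored bichromatically. Membership of $y$ in a cell is decided by reading at most $rd$ entries. Put $\ell=3rd$, which leaves room for the colors of the pairs read.

For each $(\bar a,b)$, list all legal partial inputs with at most $\ell$ entries that force some $y$ into $\mathrm{cell}(\bar a,b)$. Label each with such a $y$. These are our terms. There are at most $2^{r(r+1)}$ lists, each of length $2^{\mathrm{polylog}\,N}$.

**Step 1: hiding the edge list.** Choose the following data $\eta$ uniformly at random:

- for every pair $P$, a name $\nu(P)$ and a buffer slot $\sigma(P)$, all distinct;
- $L$ further *base names*;
- a bijection between the remaining names and the remaining buffer slots.

For a total coloring $x$, let $\eta_x$ consist of this bijection, the edges $\nu(P)\mapsto P$ for bichromatic $P$, and the edges $\nu(P)\mapsto\sigma(P)$ for monochromatic $P$. The unmatched names are the base names. The unmatched buffer slots are the $\sigma(P)$ with $P$ bichromatic. Identifying $\sigma(P)$ with $P$, what remains is an instance of 2-BAD COLORING on the base names. We call it the *middle* instance.

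Given $x$, we search a list relative to $\eta_x$, ignoring terms whose colors disagree with $x$. Let $\mathrm{Bad}(\eta,x)$ be the event that, for some list, the adversary can make the search complete $s$ rounds.

Fix $x$, and condition on the names $\nu(P)$ of the bichromatic pairs. Discard the terms that conflict with these edges, and delete these edges from the other terms. By symmetry, the rest of $\eta_x$ is a uniformly random matching of size at least $H-N^2$ between the other names and the buffer slots. It leaves at most $L$ elements unmatched on each side. By Lemma 5.1,

$$\Pr_\eta[\mathrm{Bad}(\eta,x)]\le2^{r(r+1)-s}.$$

Choose a polylogarithmic $s$ for which this is at most $2^{-r-1}/(100N)$.

**Step 2: restricting the colors.** Fix $\eta$, a list, and a matching $\mu$ of at most $2\ell s$ base names to slots $\sigma(P)$. A term is compatible when its colors agree with $x$, and each of its edges either lies in $\eta_x\cup\mu$ or has both ends uncovered by $\eta_x\cup\mu$. This condition depends on at most $5\ell$ colors.

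So the statement "one of the first $j$ terms is compatible" is a DNF of width $5\ell$ in $x$. Over all lists, all $\mu$ and all $j$, there are $2^{\mathrm{polylog}\,N}$ such DNFs.

Apply a random restriction $\rho$ to the colors, with $p=1/(10C_0\ell)$. We consider three events.

- By Håstad's lemma, all these DNFs become decision trees of polylogarithmic depth, except with probability $1/(100N)$.
- By Markov's inequality, $\Pr_{x\supseteq\rho}[\mathrm{Bad}(\eta,x)]<2^{-r-1}$, except with probability $1/(100N)$ over $(\eta,\rho)$.
- With probability at least $1/(9N)$, at least $pN$ vertices are free and $\rho$ colors equally many vertices red and blue. Indeed, with probability at least $1/3$ the number of free vertices is even and at least $pN$. Given this, balance has probability at least $1/(2N+1)$.

Fix $\eta$ and $\rho$ for which all three hold. Let $2z$ be the number of free vertices, so $z\ge N/\mathrm{polylog}\,N$. Group the fixed vertices into red–blue couples. By (P1), the middle instance is obtained from a *core* instance of 2-BAD COLORING with parameter $z$.

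From now on, positions, queries and weights refer to the core. A position determines a legal partial input of BUFFERED. Any entry of BUFFERED can be determined with $O(1)$ queries.

**Step 3: picking elements of cells.** For each list, we simulate the search by a tree of queries. A round works as follows.

1. Find the first compatible term by binary search, using the decision trees from Step 2.
2. Query the at most $5\ell$ colors relevant to that term.
3. If no edge of the term is missing, return its label.
4. Otherwise, obtain the partners of the missing edges' endpoints from queries to the middle instance.

The tree *aborts* after completing $s$ rounds. Its depth is polylogarithmic.

For every total coloring $x$ extending $\rho$ and the position reached, the simulation is a true run of the search. This has three consequences.

- If a label is returned, the position forces it into the cell.
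- If the tree aborts, then $\mathrm{Bad}(\eta,x)$ holds for all such $x$.
- The search cannot fail at a position that already determines a term of the list, since that term is compatible.

**Step 4: pigeons and holes.** The pigeons are the elements $y\in U$. The holes are the $2^r-1$ binary strings of length at most $r-1$.

Pigeon $y$ starts with empty $\bar a$ and $b$. It maintains a position that forces $(\bar a,b)$ to be valid and determines a term placing $y$ in $\mathrm{cell}(\bar a,b)$. At length $j$, it runs the tree of Step 3 for $(\bar a,b)$. Unless that tree aborts, it obtains an element $a$, and continues as follows.

- If $a=y$, it goes to hole $b$.
- If $a\ne y$ and $j=r-1$, it stops. The position now forces a solution of LONG CHOICE.
- Otherwise it appends $a$ to $\bar a$, evaluates $P_j(\bar a,y)$, appends the value to $b$, and repeats.

This defines a tree of queries of polylogarithmic depth for each pigeon. The leaves of each tree have total weight 1.

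Suppose two consistent leaves lead to the same hole $b$. Following $b$, they run the same searches and obtain the same elements. So they belong to the same pigeon, and hence are the same leaf. Lemma 4.2, with $t=2$, shows that each hole receives weight at most 1.

Next we bound the weight of aborting leaves. Fix a pigeon and a total coloring $x$ of the core, and let $L_z=z^2+1$. At a position with $m$ edges, a query has either one consistent answer agreeing with $x$, which adds no edge, or at most $L_z-m$ such answers, each adding one edge. For name queries this holds because $x$ has at most $z^2$ bichromatic pairs. Hence

$$\sum_{\text{leaves agreeing with }x}\frac1{(L_z)_m}\le1 .$$

By (4), a leaf with coloring $\chi$ and $m$ edges has weight at most $2\Pr_x[x\supseteq\chi]/(L_z)_m$. So the aborting leaves of one pigeon have total weight at most $2\Pr_{x\supseteq\rho}[\mathrm{Bad}(\eta,x)]<2^{-r}$.

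The leaves of all pigeons together have weight $2^r$. The holes receive at most $2^r-1$, and aborting leaves account for less than 1. So some leaf forces a solution of LONG CHOICE.

Extend that position by running the reduction's output tree, and then by querying the names in its output. Lemma 4.1 provides consistent answers. The resulting partial input of BUFFERED is legal, so on any completion the output is not a solution. This contradicts the correctness of the reduction. ∎

*Proof of Corollary 1.6.* We use two simple reductions, as in [PPY23]. To reduce 2-BAD COLORING to $k$-BAD COLORING, add $k-2$ fixed color classes of size $N$ and list every new bichromatic pair once. To reduce $k$-BAD COLORING to $k$-TURÁN, keep the edge list: a $(k+1)$-clique contains a monochromatic edge. Now apply Theorems 1.4 and 1.5. ∎

## 6 Relationship to Other Classes

We prove Theorem 1.3. By Theorem 1.2 and Lemma 2.1, it suffices to derive $-1\ge0$ for each problem with polylogarithmic degree and quasipolynomial weight.

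The first two derivations use the same step. If $G$ is 0/1-valued, $GS=S$ and $B\ge1$, then

$$BG-S=\tfrac1B(BG-S)^2+\tfrac1B\,S(B-S). \tag{5}$$

So $\vdash S(B-S)\ge0$ implies $\vdash BG-S\ge0$, with no increase in weight.

### 6.1 Multi-collisions

Fix a hole, and let $y$ be its load. For a set $T$ of $j$ pigeons, let $G_T$ indicate that all of them are in this hole. Put $S_T=G_T(y-j)$ and $B_j=t-1-j$. We show $\vdash B_jG_T-S_T\ge0$ by downward induction on $j$.

For $j=t-1$ we have $B_j=0$, and $S_T$ is a sum of witnessing conjunctions. For smaller $j$,

$$\sum_{p\notin T}\bigl(B_{j+1}G_{T\cup\{p\}}-S_{T\cup\{p\}}\bigr)=S_T(B_j-S_T),$$

and (5) completes the step.

At $j=0$ we obtain $\vdash t-1-y\ge0$. Summing over the holes gives $-1\ge0$. The degree is $O(t\log N)$ and the weight is $(tN)^{O(t)}$.

### 6.2 Iterated Pigeonhole

For $(\bar a,b)$ of length $j$, let $G_{\bar a,b}$ indicate validity. Put $S_{\bar a,b}=G_{\bar a,b}\,|\mathrm{cell}(\bar a,b)|$ and $B_j=2^{r-j}-1$. These polynomials have degree $O(r^2)$. We show $\vdash B_jG_{\bar a,b}-S_{\bar a,b}\ge0$ by downward induction on $j$.

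For $j=r-1$ we have $B_j=1$, and $S(S-1)$ is a sum of witnessing conjunctions, so (5) applies. For smaller $j$, any element $a$ of the cell splits the rest of the cell in two. Since $B_j=2B_{j+1}+1$,

$$\sum_{a\in U}\ \sum_{\beta\in\{0,1\}}\bigl(B_{j+1}G_{\bar aa,b\beta}-S_{\bar aa,b\beta}\bigr)=S_{\bar a,b}(B_j-S_{\bar a,b}),$$

and (5) applies again.

At $j=0$ the conclusion is $(2^r-1)-2^r\ge0$. The degree is $O(r^2)$ and the weight is $2^{O(r^2)}$.

### 6.3 Turán's Theorem

We adapt the clique-counting argument of Moon and Moser [MM62]. First work with Boolean adjacency variables on $kN$ vertices.

For an ordered $j$-tuple $T$ of distinct vertices, let $G_T$ indicate that $T$ is a clique. Let $\Gamma_T$ count its extensions to a $(j+1)$-clique. Put

$$Q_j=\sum_TG_T,\qquad \alpha_j=(k-j)N,\qquad \Delta_j=Q_{j+1}-\alpha_jQ_j.$$

A vertex either extends a given $(j+1)$-clique, or extends at most one of its $j$-subsets. Summing over cliques and vertices shows that

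$$Z_j=kN\,Q_{j+1}+jQ_{j+2}-(j+1)\sum_T\Gamma_T^2$$

is a sum of nonnegative functions of $O(k^2)$ variables each. Each such function is a nonnegative combination of conjunctions, and so is a sum of squares. Since $kN+j\alpha_{j+1}=(j+1)\alpha_j$,

$$j\Delta_{j+1}-(j+1)\alpha_j\Delta_j=Z_j+(j+1)\sum_T(\Gamma_T-\alpha_jG_T)^2 .$$

Chain these identities for $1\le j<k$, noting that $\Delta_k=Q_{k+1}$. We get $\theta Q_{k+1}-\Delta_1=\sum q^2$ for some $0<\theta\le1$. The degree is $O(k^2)$, and $\sum\|q\|^2\le(kN)^{O(k^2)}$.

Now substitute $y_P=\sum_je_{j,P}$ for the adjacency variable of $P$. For monomials $M$ and $M'$, compare $M(y)M'(y)$ with the result of substituting into their multilinear product. The difference consists of terms in which some pair has two names, and these terms are witnessing.

The polynomial $Q_{k+1}(y)$ is also a sum of witnessing conjunctions. Finally, $\Delta_1(y)$ equals $2$ minus twice the number of loops. Hence $\vdash-2\ge0$, with degree $O(k^2\log(kN))$ and weight $(kN)^{O(k^2)}$. This completes the proof of Theorem 1.3. ∎
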